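# Full Persistence in Worst-Case Constant Time

Claude

*Autonomous unpublished manuscript*

**Abstract.** Driscoll, Sarnak, Sleator and Tarjan made every linked data structure of bounded in-degree fully persistent at constant *amortized* cost per update step, and left open whether the cost can be made worst-case. We show that it can, deterministically, on the word RAM. The main tool is a structure for predecessor search in polylogarithmic-size subsets of a growing list, with worst-case constant time per operation.

## 1. Introduction

A *linked structure* consists of nodes with O(1) fields, each holding a word of data or a pointer. It is entered through a header node. An operation is a sequence of *access steps*, which read a field or follow a pointer, and *update steps*, which write a field or create a node. The structure has *bounded in-degree* if, at all times, O(1) pointers lead to each node. It is *fully persistent* if every past version can be both read and updated, each update operation producing a new version.

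### Previous results

Let n be the number of update steps so far.

| Source | Persistence | Access step | Update step |
|---|---|---|---|
| Driscoll et al. [10], fat nodes | full | O(log n) | O(log n) |
| Driscoll et al. [10], node splitting | full | O(1) | O(1) amortized |
| Dietz [7] | full | O(log log n) | O(log log n) expected amortized |
| Kopelowitz [12] | full | O(log log n) | O(log log n) expected |
| Dietz and Raman [8], Brodal [2] | partial only | O(1) | O(1) |
| **This paper** | **full** | **O(1)** | **O(1)** |

Unqualified bounds are worst-case. The rows with non-constant bounds do not need bounded in-degree. Straka [17] studies worst-case persistent arrays further.

For partial persistence, where only the newest version may be updated, amortization was removed in the 1990s, first on the RAM [8] and then on the pointer machine [2]. For full persistence the question remained open (see, e.g., [6]). We know of no earlier general transformation with worst-case time o(log log n) per step.

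### New results

We use the standard word RAM with words of Ω(log n) bits. All algorithms are deterministic.

**Theorem 1.** Every linked structure of bounded in-degree can be made fully persistent so that each access step and each update step takes O(1) worst-case time. The space after n update steps is O(n) words.

Now consider a list whose elements are partitioned into sets, with two operations.

- insert(y, S) creates an element immediately after y, or at the front of the list, and puts it in the new or existing set S.
- locate(S, q), for any list element q, returns the last element of S that is ≤ q and the first that is > q.

**Theorem 2.** Fix d. If after n insertions every set has size O(log^d n), then both operations can be supported in O(1) worst-case time and O(n) space.

For integer keys, this is what dynamic fusion trees achieve [15]. List elements have no fixed integer keys, and order-preserving labels change too often for the sets to be told of every change.

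### Approach

Our division of labour resembles that in the confluent persistence scheme of Collette, Iacono and Langerman [5]. There, every node stores a compressed history. Sampled versions, called *senators*, link neighbouring histories by fractional cascading [3]. The remaining step is to locate a version in a small compressed tree, and it is resolved by one global path decomposition.

We let the pieces between senators have logarithmic size. Senators can then be created on a schedule, with no cascades (Section 3). The difficulty moves to the remaining step, which must now take O(1) time on a piece of non-constant size. We store a piece as a compressed subtree of a global tree and guide the search by global path information. Our global tree records how buckets of the list were split, and the information is its heavy and light edges [16] (Sections 4 and 5).

We also use blind trie search [1] and weight-balanced partitions of a list [7, 12].

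## 2. Tools

We use the following known results. The time bounds in T1–T3 are deterministic and worst-case, and the space is linear.

- **T1.** A list can be maintained under insertions and order comparisons in O(1) time [9, 11].
- **T2.** A tree can be maintained under leaf insertions and lowest common ancestor (LCA) queries in O(1) time [4].
- **T3.** A *fusion node* maintains up to w^{1/4} integers of w bits under insertions and rank queries in O(1) time [15].
- **T4.** A polynomial-time function of (log N)/4 bits can be tabulated in O(√N) time.

Arrays grow by incremental doubling. The next lemma is a form of the largest-first rule of [9, 13].

**Lemma 3 (scheduler).** Objects receive *hits* one at a time. After every β-th hit, one object may be *selected*. With O(1) worst-case time per hit, we can ensure that an object with m hits has been selected between m/β − 2 − ln ν and m/β times, where ν is the number of objects so far.

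*Proof.* The counter of an object is its number of hits minus β times its number of selections. Select an object with the largest counter, provided that counter is at least β.

Fix a prefix of the history with ν objects, giving counter 0 to those not yet created. Put μ_j = β(1 + H_ν − H_j), where H_j is the j-th harmonic number. We claim that after each round of β hits and its selection, any j counters have average at most μ_j.

The hits of a round raise any sum by at most β. If nothing is selected, all counters are below β ≤ μ_j. A set containing the selected counter loses β again. For a set of j counters not containing it, adding the selected counter just before the selection does not lower the average. So that average is at most μ_{j+1} + β/(j+1) = μ_j. This proves the claim, and no counter ever exceeds μ_1 + β ≤ β(2 + ln ν).

Keep a list of objects for each counter value, and a pointer at or above the largest value. A selection lowers the maximum by at most β. Moving the pointer one place per hit therefore makes it exact by the next selection. ∎

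**Splitting by replay.** We often partition an ordered collection into intervals called *blocks*, each with its own structure supporting O(1)-time insertion. A new element joins the block of its predecessor. A block keeps its elements in a sorted linked list, and also in an array in order of arrival.

After a block has received L insertions since its birth, it starts a job. The job finds the median of the elements then present. It then *replays* all elements, in order of arrival, into two fresh blocks, one on each side of that median. An element is placed after the element that preceded it when it arrived, or at the front if that element is not in the same fresh block. Each further insertion into the block advances the job by a sufficiently large constant number of steps.

**Lemma 4.** Suppose the first block starts with at most L elements, and each block is split after receiving between 2L and 4L insertions. Then blocks have size at most 12L, and a split takes O(1) time.

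*Proof.* A block born with at most 8L elements has children born with at most ⌈9L/2⌉ + 3L ≤ 8L. So the job has O(L) work. It catches up within L insertions of its start and stays caught up.

Each element points to its current copy and to its replayed copy, and uses the latter once its block is flagged dead. Splitting sets that flag. ∎

The same proof allows L to grow over time, if each block uses the value at the start of its job.

**Several sets per element.** To put an element x in several sets, represent it by adjacent elements x⁻ and x⁺. Insert one copy after x⁻ for each set, and use x⁺ in queries.

## 3. Theorem 2 implies Theorem 1

Give each node back pointers, so that its contents list all its *neighbours*. There are at most δ = O(1) of them. An update step changes the contents of at most three nodes.

We use the version list of [10]. Each *position* in it has a state of the whole structure. In the first position, no node exists. To derive version v from version u, insert positions v and v′ immediately after u, both with the state of u. We count this as an update step. The update steps of the operation then change only the state at v.

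### Catalogs

Each node x has a *catalog* of entries sorted by position. At each position it has at most one *record*, followed by at most one *stub*. A record at t stores the contents of x at t and, for each neighbour y at t, a pointer to a stub of y at t. Every catalog starts with a record at the first position.

Catalogs are partitioned into blocks with L = C⌈log(n+2)⌉, for a large constant C. A block is split after 2L insertions. It stores its entries and, separately, its records as sets of Theorem 2.

The *boundary* of a block is the position of its first entry. A position t is a *senator* of y if y and all its neighbours at t have records at t. We maintain two invariants.

- **(R)** The contents of x at t are those in its last record at or before t.
- **(S)** In each catalog the first boundary is a senator, and so is at least one of any two consecutive boundaries.

The *finger* for (x, t) is the last block of x whose boundary is at most t. Each version points to a stub of the header at its own position, which supplies the first finger.

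### Access steps

By (S), the last record of x at or before t lies in the finger or in one of the two preceding blocks. So O(1) calls to locate find it. Let t₀ be its position.

To move to a neighbour y, follow the pointer to the stub of y at t₀. By (R), x and y are neighbours throughout [t₀, t]. Since x has no record in (t₀, t], y has no senator there. By (S), y has at most one boundary there. The finger for (y, t) is therefore the block of the stub or the next block.

### Update steps

To *publish* x at t is to create its record at t and the stubs that record needs, where these are missing. Given the finger, this takes O(1) time.

An update step publishes each node it changes, at both v′ and v. It then overwrites their records at v, adding stubs for newly adjacent nodes. This preserves (R). Senators remain senators, because any new neighbour has a record at v.

During an update operation, we store the finger for (x, v) in x itself. When that block splits, the stored finger is corrected in O(1) time. Thus all nodes reached earlier in the operation remain accessible. Query operations change nothing.

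### Maintaining (S)

To *service* a block of y, make its boundary and the next boundary senators, by publishing y and its neighbours at those positions. This inserts O(δ²) entries.

Count every entry insertion as a hit on its block. Apply Lemma 3 with a constant β that is at least twice the number of entries inserted by a service. At the end of each update step, service all selected live blocks, including any selected during these services. By the choice of β, a step causes O(1) services and O(1) hits.

There are O(n) blocks. For large C, Lemma 3 shows that a block is selected by its L-th hit, so it is serviced before its 2L-th. Each new boundary therefore lies between two senator boundaries, or between one and the end of the catalog. This preserves (S).

Every step takes O(1) time, and only update steps allocate memory. ∎

## 4. Enlarging the capacity of a list structure

Fix a sufficiently large bound N on the number of insertions. Let k = ⌊(log N)^ε⌋, where ε > 0 is a small constant chosen in Section 5.

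A *list structure of capacity m* can be created in O(1) time. It supports insert and locate in O(1) worst-case time, for up to m insertions and sets of size at most k. Instances share the tables of T4. They also share one T1 structure, as their elements are copies of elements of the outermost list, and one T2 structure, in which their trees hang from a common path.

We build a structure of capacity 2^ℓ, where k ≤ ℓ ≤ ⌈log N⌉, from structures of capacity 12ℓβ. The parameters β ≥ D ≥ ℓ³ are also fixed in Section 5. Put

  Q = 2ℓ,  M = ⌈ℓ / log D⌉ + 2,  K = k(4M+4),  T_r = D^r.

A set will store a short *separator* between consecutive elements, and a query will evaluate all separators in one table lookup. Separators are reliable only for queries close to the set. The set therefore also remembers a light side at each branching of its compressed tree. We show that this makes the lookup accurate enough for two LCA queries to finish the search.

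### 4.1 Buckets and ticks

Partition the list into blocks, called *buckets*, with L = ℓβ. Each bucket has a list structure of capacity 12L. The part of a set S lying in the bucket is a set of that structure, called a *piece* of S.

The *bucket tree* is the binary tree recording the splits. Its leaves are the live buckets. A node counts as its own ancestor.

Each insertion is a hit on its bucket in Lemma 3. When a live bucket is selected, it receives a *tick*. This is a computation of O(β) steps, spread over the next β insertions and finished before the next selection. The Q-th tick of a bucket splits it. By Lemma 3, the bucket has then received between 2L and 4L insertions, so Lemma 4 applies.

A tick has three stages.

1. It privately computes its changes to the tree and to the structures of Section 4.2.
2. It *commits* these changes in O(1) time.
3. It performs O(β) constant-time operations on sets, each without interruption.

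To make the commit atomic, every value written in stage 1 and read by other operations has two copies tagged with tick numbers. Committing increments a counter. Other operations always see the state at the last commit.

Define the *weight* W(u) as Q plus the number of ticks at u and its descendants. If b has children b₀ and b₁, then W(b) = W(b₀) + W(b₁). Put λ(b) = min(W(b₀), W(b₁)).

Weights are at most 2^ℓ. There are at most W(u)/Q leaves below u, so

  **(1)** at most 6βW(u) elements lie below u.

Call a node *y-light* if its weight is at most y times that of its sibling. A root path has at most ℓ nodes that are 1-light, and O(yℓ) that are y-light.

These nodes can be listed in time polynomial in y and ℓ. A balanced tree over the Euler tour gives the weights, and jump pointers let us binary search for each increase in weight by a factor 1 + 1/y.

Each internal node b stores λ(b) and a lighter child. A tick changes these only at parents of 1-light ancestors of its bucket.

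### 4.2 Zones, fences and labels

We maintain a string of *tokens* in which each tree node has an interval, its *span*. A *margin* is a run of padding tokens.

- The span of a leaf is: margin, leaf token, margin.
- The span of an internal node b is: margin, span(b₀), margin, span(b₁), margin.

We identify a leaf with its token. A tick at u makes the following changes.

- It adds ℓ tokens to each margin of u.
- For each 1-light ancestor of u, it adds one token to each of the three margins of that ancestor's parent.
- If it splits u, it replaces the leaf token by two leaf tokens with a margin of Q tokens between them. The new leaves have empty margins.

Every addition is made by *duplicating* a token in place: the leaf token in the first and third cases, and a token of the same margin in the second. A tick makes at most 8ℓ duplications, so the string has at most 2^ℓ tokens. Moreover,

  **(2)** |span(u)| ≤ 8ℓW(u), and each margin of an internal node b has length at least λ(b).

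The two outer margins of an internal node also have length at least 2ℓ².

**Zones.** For each level r = 0, …, M, the string is partitioned into live *zones*, initially just one. A *fence* is a permanent boundary between tokens. A duplicate is created on the same side of every fence as its original.

When a level-r zone reaches length 8T_r, we *plan* a level-r fence at its midpoint. If the midpoint is strictly inside a span of length at most T_r, we move the fence to the left end of the largest such span. The fence defines two child zones. After T_r more duplications in the zone, the zone dies and its children become live.

The zones of each level thus form a binary *zone tree*. Live zones have length at most 9T_r, and they are born with length between 3T_r and 6T_r. Levels M−2 and above never get a fence. Since spans are nested or disjoint, and never shrink,

  **(3)** no level-r fence lies strictly inside a span of length at most T_r.

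When planned, a fence gets a *name* of O(log D) bits that differs from the names of all level-r fences within distance 10T_{r+2}. There are O(D²) such fences. Distances never shrink, so fences of the same level this close always have different names.

The *code* of a zone is its depth modulo 2K+1, together with the last K turns on its root path. Suppose two zones are at distance at most K in their zone tree. Their codes then determine their depth difference and their paths from their LCA. In particular, the codes tell whether one is an ancestor of the other and, if not, which is to the left.

**Zone jobs.** Between planning its fence and dying, a level-r zone does the following.

1. It walks 9T_{r+2} tokens from the fence in each direction, *relabelling* each leaf it meets.
2. It declares the fence *ready*.
3. It walks across the zone, relabelling each leaf it meets. If r ≥ 2, it also *requests a refresh* (Section 4.3) for each index in that leaf's arrival array that is congruent to the zone's depth modulo M.

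Requests cover indices up to 12L. They are executed in stage 3 of the tick that makes them, and ignored if the index is unused or the bucket is dead.

The job has O(D²T_r) walking steps. To count its requests, note that each non-root leaf span is adjacent to an outer margin of its parent, and distinct leaves have distinct such margins. For r ≥ 2, the zone therefore ends with O(T_r/ℓ²) leaves. At most twice as many nodes were leaves in it during the job. So the job makes O(T_r β/(ℓM)) requests.

It suffices to do O(D²) walking steps and O(β/(ℓM)) requests per duplication. Summing over the levels and over the 8ℓ duplications,

  **(4)** a tick makes O(ℓMD²) relabellings and O(β) requests.

**Labels.** A leaf v is labelled at birth and whenever a job relabels it. The label is computed from the state at the end of stage 1 of that tick. It has two parts.

- The *summary* gives, for every level, the names of the nearest ready fences to the left and right of v. The ends of the string count as ready fences with two reserved names.
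- For each level i ≥ 2, let G_i(v) be the deepest zone defined so far that contains v. The label holds its code. It also holds a *directory* for G_i(v) and for each of its K nearest proper ancestors. The directory of a zone F lists the level-(i−2) fences inside F that have been planned so far, excluding those planned after F died. For each, it gives the name and the side on which v lies.

The names within a directory are distinct. A label has (kD)^{O(1)} bits. With the tokens and fences in balanced trees, and each zone saving its fence list when it dies, a label is computed in (kD)^{O(1)} time.

The leaf also keeps a pointer to each G_i(v). By step 3 of the jobs, the stored G_i(v) is always the live zone of v or a child of it. Likewise, each level-r fence in the stored summary is either an end of the live level-r zone of v or the ready fence inside that zone.

**Lemma 5 (separators).** Given leaves s < s′, we can compute in O(1) time a *separator* (r, name of f, code of F) such that:

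- f is a level-r fence between s and s′;
- s and s′ share a live zone at every level above r;
- F is their live zone at level r+2.

At any later time, let v be a leaf whose live level-(r+2) zone is at distance less than K from F in the zone tree. Then the separator and the label of v determine on which side of f the leaf v lies.

*Proof.* Let r be the highest level at which the two summaries differ in both the left name and the right name. Let f be the right fence in the summary of s at that level. Summaries have O(M log D) = O(log N) bits, so O(1) table lookups find r. The pointer to G_{r+2}(s) gives F.

Let r* be the highest level at which s and s′ are in different live zones. It exists, because a margin of at least Q > 9T₀ tokens separates them. They share a zone at level r*+1, so the level-r* fences in their summaries lie within distance 10T_{r*+2} of each other. The two left fences are distinct, and so are the two right fences. Hence both names differ, and r ≥ r*.

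If r = r*, then f is at or before the right end of the zone of s, so it lies between s and s′. If r > r*, the two leaves share a level-r zone. Both names can then differ only if the ready fence of that zone is the right fence of s and the left fence of s′. Again f lies between them.

For the last claim, put G = G_{r+2}(v). It is within distance K of F. It is not a proper ancestor of F, because F has been live and G has not died. If F and G are disjoint, their codes give the answer.

Otherwise F is an ancestor of G, so the label contains a directory of F. We show that the label was computed after f was planned. This is clear if v was born after the planning. If v is older, then when the separator was made, v lay in the live zone F and hence within 9T_{r+2} tokens of f. As f was ready, step 1 of its job had already met v. In both cases the directory lists f. ∎

### 4.3 Representing a set

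A *gap* of S is a pair of consecutive elements of S. To *test* a gap, look at the leaves containing its two ends. If they are equal, declare the gap *local*. Otherwise give it a new separator by Lemma 5. The level r of that separator is the *rank* of the gap, and the LCA of the two leaves is its *branch*. Distinct gaps have distinct branches. The fence stays between the two ends when buckets split.

To *refresh* an element is to test the gaps next to it. An element is refreshed when it is inserted, when its bucket replays it, and when a zone job requests it. Every element of a bucket is replayed before the bucket dies. Hence

  **(5)** since the last test of a gap, each of its ends has been in at most two buckets.

In particular, the ends of a local gap lie in one leaf or in two sibling leaves. A *group* is a maximal run of elements joined by local gaps. It too lies in one leaf or in two sibling leaves.

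Write S_c for the elements of S below a node c. Its *boundary gaps* are the gaps with exactly one end in S_c. If c is a child of a branch b, then S_c extends from the gap of b to the nearest gap in that direction with a shallower branch, or to the end of S. Its boundary gaps are non-local, so it is a union of groups.

**Marks.** S has a *mark* for each of its branches b. To *set* the mark:

1. let its *marked node* c be the lighter child of b;
2. give it the *stamp* m = W(c) = λ(b);
3. append it to a queue at c;
4. test the boundary gaps of S_c.

A mark is first set when a refresh discovers its branch, after the tests of that refresh. When an insertion divides a gap with branch b, one of the two new gaps has branch b and inherits the mark.

A mark is *due* if W(c) ≥ ℓm. To *repair* a due mark is to remove it from its queue and set it again. In stage 3, a tick repairs due marks from the queues of its bucket's ancestors, lowest ancestor first. It stops when none remain or 100β have been repaired. Stamps are nondecreasing along a queue, so the due marks are at the front.

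**Storage.** S keeps its elements and marks in arrays, and the depths of its branches in a fusion node. It also keeps two short strings.

- The *shape* gives the sorted order of the elements. For each non-local gap, it gives the index of the mark, the marked direction, and the position of the branch depth among all branch depths. It has O(k log k) bits.
- The *sketch* gives, for each gap in order, its separator or the fact that it is local. It has σ = O(k(K + log D)) bits.

Section 5 ensures σ = o(log N). By T4, any polynomial-time manipulation of these strings takes O(1) time. Tests, refreshes and repairs therefore take O(1) time.

To perform insert(y, S), call locate(S, y) and put the new element in the bucket of y. An insertion at the front goes to the first bucket. If a neighbour of the new element in S lies in that bucket, use that neighbour's piece. Otherwise start a new piece. Then update S, refresh the new element, and advance the background work.

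### 4.4 Two invariants

The first invariant says that separators remain readable near the set.

**Lemma 6.** Let a gap γ have rank r and a separator with zone F. Let x ∈ S be such that every gap between x and γ is local or has rank at most r. Then the live level-(r+2) zone of x is at distance less than K from F.

*Proof.* We first show that, since the last test of a gap, the level-i zone (i ≥ 2) of an end y has been replaced by a child at most 2M+2 times.

Such a zone needs at least 2T_i > 8ℓ duplications before it starts its job. So its job starts in a later tick than its birth, and successive replacements occur in different ticks.

Suppose M+2 replacements occurred while y stayed in one bucket, where its array index is fixed. The zones born in the first M of them have consecutive depths. One of their jobs requested a refresh of y, and the request was executed before the last replacement. That tested the gap, a contradiction. The bound 2M+2 now follows from (5).

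At its last test, each gap between x and γ had both ends in one level-(r+2) zone. Their live zones are now at distance at most 4M+4. The live zones of the ends of γ are within distance 2M+2 of F. Summing over fewer than k gaps proves the lemma. ∎

The second invariant says that marked nodes remain small.

**Lemma 7.** A mark with marked node c and stamp m always satisfies W(c) ≤ 2ℓm.

*Proof.* We first show that, at any time, the number of repairs ever made from queues in the subtree of c is at most 48βW(c).

Consider the successive stamps m₁ ≤ m₂ ≤ … of one mark at a branch b. We claim that m_{j+2} ≥ ℓm_j. At the first of the two repairs, the marked child has weight at least ℓm_j. If that child is marked again, then m_{j+1} ≥ ℓm_j. Otherwise, at the second repair both children have weight at least ℓm_j. This proves the claim. So a mark receives at most two stamps in any interval (y/ℓ, y].

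At most 6βy marks at b ever receive a stamp ≤ y. Indeed, consider the last time such a stamp is issued. These marks belong to distinct sets, and each of those sets has an element below the lighter child of b. Now apply (1).

Let P_b be the number of marks at b. Summing over y = λ(b)/ℓ^j for j ≥ 0, the number of repairs at b is at most

  2P_b + 12βλ(b) Σ_{j≥1} ℓ^{−j} ≤ 2P_b + 24βλ(b)/ℓ.

Now sum over the internal nodes b in the subtree of c. A set has fewer branches than elements there, so ΣP_b ≤ 6βW(c) by (1). Also Σλ(b) ≤ W(c) log W(c) ≤ ℓW(c), by induction on the additive weights. These branches account for at most 36βW(c) repairs.

It remains to count repairs from the queue of c itself. A mark enters that queue at most once with a stamp in (y/ℓ, y], and at most 6βy marks do so. Summing over y = W(c)/ℓ^j gives at most 12βW(c) repairs. The total is at most 48βW(c).

Suppose a mark is still unrepaired at the end of the tick in which W(c) reaches 2ℓm. It was due during each of the last ℓm ticks below c. Each of those ticks therefore made 100β repairs, all from queues in the subtree of c. That is 50βW(c) repairs, a contradiction. ∎

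The sibling of a marked node has weight at least m. So every node with a nonempty queue is 2ℓ-light, and a tick can list the queues it needs in ℓ^{O(1)} time.

### 4.5 Answering locate(S, q)

After comparing q with the first and last elements of S, we may assume that x ≤ q < x′ for a gap γ* = (x, x′). We must find γ*.

Let v be the leaf containing q. Let e be the lowest marked node of S above both x and x′, or the root if there is none. Then v lies below e.

The *blind search* starts with the range S. While the range contains a non-local gap, it takes one of maximum rank, evaluates its separator using the label of v, and keeps the indicated side. When the hypothesis of Lemma 5 fails, the answer may be arbitrary. The result is a group, and it depends only on the sketch of S and the label of v.

**Lemma 8.** The blind search returns a group contained in S_e.

*Proof.* Assume e is not the root, and let m be its stamp. Each boundary gap of S_e was last tested no earlier than the last setting of this mark. At that test, a whole margin of the parent of e lay between the two ends of the gap. By (2), that margin had length at least m.

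Let r₀ be the least rank of a boundary gap. The ends of that gap shared a level-(r₀+1) zone when it was tested, so m ≤ 9T_{r₀+1}. By (2) and Lemma 7,

  |span(e)| ≤ 16ℓ²m ≤ 144ℓ²T_{r₀+1} ≤ T_{r₀+2}.

By (3), v shares a live zone with all of S_e at every level from r₀+2 upward.

We show that the range always meets S_e. This is preserved if the range is contained in S_e, or if the chosen gap has both ends in S_e.

Otherwise the range contains a boundary gap, so the chosen gap has rank r ≥ r₀. Take an element y of S_e in the range. Since r is the maximum rank in the range, Lemma 6 applies to y. Since v and y share their level-(r+2) zone, Lemma 5 shows that the separator is evaluated correctly. All of S_e lies on one side of its fence. So does v, which lies between the leaves of x and x′, inclusive. The search keeps that side.

Finally, S_e is a union of groups, so a group that meets it is contained in it. ∎

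Given the returned group, three constant-time steps finish the query.

**Step 1: find e.** Take an element y of the group. Let e′ be the lowest marked node of S above both y and v, or the root if there is none. A marked node above y is also above v exactly when its parent is shallower than the LCA of v and the leaf of y. So one LCA query, the fusion node and the shape give the range S_{e′}.

By Lemma 8, e′ is e or a descendant of e. Check by comparisons whether γ* is a boundary gap of S_{e′}, and stop if it is. Otherwise both ends of γ* lie in S_{e′}, because q lies below e′ and S_{e′} is nonempty. Hence e′ = e.

**Step 2: follow the unmarked sides.** Starting from S_e, repeatedly split the range at its shallowest branch and keep the unmarked side, until a group g remains. This is one lookup on the shape. By the choice of e, no discarded side contains both ends of γ*.

If the first or last element of g lies in v, query the piece of S in v. It returns at least one end of γ*, and we are done. This always happens when γ* is local, since then both its ends lie in g, and g occupies one leaf or two sibling leaves.

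**Step 3: check two candidates.** Now γ* has a branch b. The descent in Step 2 reached b, so g lies below the unmarked child of b. Take y′ in g, and let a be the LCA of v and the leaf of y′. Then a is b or a descendant of b. Consider the non-local gaps in order from y′ toward q.

- If a = b, then γ* is the first whose branch has depth at most depth(a).
- If a ≠ b, then γ* is a boundary gap of S_a. It is the first whose branch has depth less than depth(a).

The fusion node and the shape give both candidates, and comparisons decide between them.

## 5. Proof of Theorem 2

Two requirements remain. The blind search must take O(1) time, and stage 1 of a tick must take O(β) time.

By (4), stage 1 takes (kD)^{O(1)}·X time, where X ≥ 1 is the time spent preprocessing each new label. Stage 3 takes O(β) time. We meet both requirements at three successive scales.

**Capacity k^{O(1)}.** Identify elements by their order of arrival. The whole state, consisting of the list order and the partition into sets, has k^{O(1)} bits. Both operations are table lookups.

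**Capacity 2^ℓ for ℓ = k¹².** Apply Section 4 with D = ℓ³. Labels and sketches have k^{O(1)} bits, so the blind search is one lookup in a shared table. Here X = 1, and β = k^{O(1)} suffices. The buckets use the first structure.

The exponents so far are absolute constants. Fix ε small enough that all these strings have o(log N) bits and T3 applies to k keys.

**Capacity 2^ℓ for k¹² < ℓ ≤ ⌈log N⌉.** Apply Section 4 with D = 2^{⌈√ℓ⌉}. Then M = O(√ℓ), and

  σ = O(k²√ℓ) = O(ℓ^{2/3}) = o(log N).

Whenever a leaf is labelled, tabulate the result of its blind search for all 2^σ sketches. The blind search is then one lookup in the table of v.

Here X = 2^{O(ℓ^{2/3})}, so β = 2^{O(ℓ^{2/3})} suffices. For large N, the buckets need capacity 12ℓβ ≤ 2^{⌈ℓ^{3/4}⌉}.

**Combining the scales.** Starting from ℓ = ⌈log N⌉, the map ℓ ↦ ⌈ℓ^{3/4}⌉ reaches a value at most k¹² after O(log(1/ε)) = O(1) applications. At each stage, an operation does O(1) work and makes O(1) calls to the next stage. We obtain a list structure of capacity N, after O(√N) time for tables. An insertion accounts for O(1) words of memory, and queries allocate none.

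**Sets of polylogarithmic size.** Add a sentinel −∞ to each set. Partition the set into blocks with L = ⌊k/12⌋, each split after 2L insertions and stored as a set of size at most k. Store the first elements of the blocks in the same way, recursively.

Each level receives at most one insertion for every 2L insertions into the level below. So there are O(d/ε) levels. A query descends through them, and an insertion causes at most one split on each.

**Unknown N.** Use global rebuilding [14], starting from a large constant N. When n reaches N/2, begin building the tables and the structure for 2N, and replay all insertions at a sufficiently large constant rate. The new structure has caught up by the time n reaches N. Each element and set keeps a pointer to its new copy, so the switch takes O(1) time. The total space is O(n). ∎

This completes the proofs of Theorems 1 and 2. The constants are large, and the construction relies on table lookup. Whether Theorem 1 holds on a pointer machine remains open.
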